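\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\kk}{\Bbbk}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\hfk}{\widehat{\mathit{HFK}}}
\newcommand{\GC}{\mathit{GC}}
\newcommand{\GH}{\mathit{GH}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\CKh}{\mathit{CKh}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}

\begin{document}

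\title[From Khovanov homology to knot Floer homology via grids]{A Grid Diagram Proof of the Spectral Sequence from Khovanov Homology to Knot Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dowlin proved Rasmussen's rank conjecture by constructing a spectral sequence over $\Q$ from the reduced Khovanov homology of a knot to the knot Floer homology of its mirror. We give a short combinatorial proof of this theorem. After the grid complex is tensored with a Clifford module, an unoriented skein triangle follows from three identities between $2\times 2$ matrices, and the maps at different crossings anticommute exactly. The proof works over $\Z$, and hence over every field.
\end{abstract}

\maketitle

\section{Introduction}

Khovanov homology \cite{Kh00} categorifies the Jones polynomial, and knot Floer homology \cite{OS04,Ra03} categorifies the Alexander polynomial. Rasmussen conjectured that, in their reduced forms, the first always has rank at least that of the second \cite{Ra05}. The aim of this paper is to give a simple proof of the following theorem, which for $\kk=\Q$ is the main result of Dowlin \cite{Do}.

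\begin{thm}\label{main}
Let $K$ be a knot in $S^3$ with mirror $m(K)$, and let $\kk$ be a commutative ring. There is a spectral sequence with $E_2=\overline{\Kh}(K;\kk)$ converging to $\delta$-graded $\hfk(m(K);\kk)$. The $\delta$-gradings on the two sides correspond up to an overall shift.
\end{thm}

\begin{cor}\label{rank}
Over any field $\F$, we have $\rk\overline{\Kh}(K;\F)\ge\rk\hfk(K;\F)$.
\end{cor}

Here $\gr_\delta=\gr_q-2\gr_h$ on Khovanov homology, where $\gr_h$ and $\gr_q$ are the homological and quantum gradings. On knot Floer homology $\gr_\delta=2M-2A$, where $M$ and $A$ are the Maslov and Alexander gradings. We also recover Dowlin's restriction on the differentials.

\begin{thm}\label{degrees}
For $r\ge2$, the differential $d_r$ in Theorem \ref{main} has bidegree $(r,2r-2)$ with respect to $(\gr_h,\gr_q)$. It vanishes when $r$ is even.
\end{thm}

Dowlin's proof deforms the oriented cube of resolutions for knot Floer homology. It needs the Floer homology of singular links, MOY moves, a special family of braid diagrams and signed counts of holomorphic discs, and it divides by $2$. Nahm \cite{Na1,Na2} later proved the case $\kk=\Z/2$ by constructing an unoriented skein triangle from holomorphic polygons and modifying it so that it can be iterated. Another route to the rank inequality in characteristic zero is to combine the instanton spectral sequence of Kronheimer and Mrowka \cite{KM} with the isomorphism between sutured instanton and Heegaard Floer homology announced in \cite{SHI}. Manolescu's older skein triangle \cite{Ma} has a grid diagram proof, due to Wong \cite{Wo}, but the $E_2$ page obtained by iterating that triangle is not a link invariant \cite{BL}.

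Our proof takes place on a single grid, and the only polygons it counts are the rectangles in the usual grid differential. From knot Floer theory it uses only the foundations of grid homology \cite{MOS,MOST,Sa}. A crossing and its two resolutions correspond to three placements of markings in a pair of adjacent columns. Give every marking its own variable. The grid differential then squares to a quadratic form, which we cancel by a Clifford module built from the rows and columns. Next, at each crossing, factor the variables of the three moving markings as $U_i=a_ib_i$, with one factor for each of the two columns. The skein maps become the matrices
\[
\begin{pmatrix} b_i\theta&1\\-a_{i+1}&-b_{i-1}\theta\end{pmatrix},\qquad i\in\Z/3,
\]
where $\theta$ is an element of the Clifford algebra with $\theta^2=1$. They define a cube of resolutions with no diagonal maps. Its $E_1$ page is the Khovanov complex, and its homology is grid homology.

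As in \cite{Do}, there is a version for links that starts from the pointed Khovanov homology $\widehat{\Kh}(L)$ of Baldwin, Levine and Sarkar \cite{BLS}, normalized as in Section \ref{khback}.

\begin{thm}\label{links}
For any link $L$ in $S^3$ there is a spectral sequence with $E_2=\widehat{\Kh}(L;\kk)$ converging to $\delta$-graded $\hfk(m(L);\kk)$, up to an overall grading shift. Its differentials are as in Theorem \ref{degrees}.
\end{thm}

\begin{cor}\label{linkrank}
If $L$ has $l$ components and $\F$ is a field, then $2^{l-1}\rk\overline{\Kh}(L;\F)\ge\rk\hfk(L;\F)$.
\end{cor}

This inequality is \cite[Conjecture 1.1]{BLS}. To our knowledge, the results above are new over $\Z$ and in odd characteristic.

Several ingredients are borrowed. From \cite{Do} we take the ideas of cancelling the curvature of a weighted Floer complex by a linear matrix factorization, and of recognizing the edge maps through the module structure. Determining the edge maps from the skein triangle follows Nahm \cite{Na1}. Our local picture is close to Wong's \cite{Wo}. Factorizations $U=ab$ of a basepoint variable occur in the bordered algebras of Ozsv\'ath and Szab\'o \cite{OS18} and in Zibrowius's peculiar modules \cite{Zi}. What we add is the Clifford module of Section \ref{cliff} and the matrix form of the triangle.

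The paper is organized as follows. Section \ref{construction} constructs the complex and proves the skein triangle. Section \ref{background} reviews Khovanov homology and grid homology. Section \ref{vertex} computes the homology at a vertex of the cube. Section \ref{khovanov} identifies the $E_1$ page, Section \ref{floer} identifies the total homology, and Section \ref{final} deduces the theorems.

\section{Construction of the complex $\widehat C(D)$}\label{construction}

All modules carry a $\Z/2$-grading, called parity. Polynomial variables are even, and odd operators on different tensor factors anticommute.

\subsection{The grid and the cube of resolutions}

A \emph{grid diagram} is an $N\times N$ array of squares with two marked squares in each row and each column. Joining the markings in each row and column, with vertical segments passing over horizontal ones, gives a link diagram. An orientation divides the markings into $O$'s and $X$'s, with horizontal segments running from $O$ to $X$.

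Let $D$ be a diagram of an oriented $l$-component link $L$, with set of crossings $c(D)\neq\emptyset$. By a planar isotopy, put each crossing in a small box where it looks like position $2$ of Figure \ref{local}. Draw the rest of $D$ with horizontal and vertical segments in general position. Finally, bring the two vertical segments in each box so close together that no other vertical segment has its horizontal coordinate between theirs. The corners are now the markings of a grid diagram $\G$ for $L$. Adding corners if necessary, choose $O$ markings $p_1,\dots,p_l$, one on each component, whose rows contain no marking from a box. Number the rows so that $p_1$ is in row $1$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.72]
\begin{scope}
\draw[gray!50] (0,0) grid (2,4);
\draw[thick] (-1,.5)--(1.5,.5)--(1.5,3.5)--(-1,3.5);
\draw[thick] (-1,1.5)--(.5,1.5)--(.5,2.5)--(-1,2.5);
\fill (1.5,.5) circle (.13); \fill (.5,1.5) circle (.13);
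\fill (.5,2.5) circle (.13); \fill (1.5,3.5) circle (.13);
\node at (-1.6,.5) {$m_1$}; \node at (-1.6,1.5) {$m_2$};
\node at (-1.6,2.5) {$m_3$}; \node at (-1.6,3.5) {$m_4$};
\node at (.6,-.7) {position $1$};
\end{scope}
\begin{scope}[xshift=4.8cm]
\draw[gray!50] (0,0) grid (2,4);
\draw[thick] (-1,1.5)--(.28,1.5);
\draw[thick] (.72,1.5)--(1.5,1.5)--(1.5,3.5)--(-1,3.5);
\draw[thick] (-1,.5)--(.5,.5)--(.5,2.5)--(-1,2.5);
\fill (.5,.5) circle (.13); \fill (1.5,1.5) circle (.13);
\fill (.5,2.5) circle (.13); \fill (1.5,3.5) circle (.13);
\node at (.6,-.7) {position $2$};
\end{scope}
\begin{scope}[xshift=9.6cm]
\draw[gray!50] (0,0) grid (2,4);
\draw[thick] (-1,.5)--(.5,.5)--(.5,1.5)--(-1,1.5);
\draw[thick] (-1,2.5)--(1.5,2.5)--(1.5,3.5)--(-1,3.5);
\fill (.5,.5) circle (.13); \fill (.5,1.5) circle (.13);
\fill (1.5,2.5) circle (.13); \fill (1.5,3.5) circle (.13);
\node at (.6,-.7) {position $3$};
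\end{scope}
\begin{scope}[xshift=14cm]
\draw[gray!50] (0,0) grid (2,4);
\draw (1,0)--(1,4.2) node[above] {$\beta_c$};
\node at (.5,.5) {$a_1$}; \node at (1.5,.5) {$b_1$};
\node at (.5,1.5) {$a_2$}; \node at (1.5,1.5) {$b_2$};
\node at (.5,2.5) {$a_3$}; \node at (1.5,2.5) {$b_3$};
\node at (.5,3.5) {$1$}; \node at (1.5,3.5) {$U_4$};
\node at (1,-.7) {weights};
\end{scope}
\end{tikzpicture}
\caption{The two columns at a crossing. The four rows need not be consecutive.}\label{local}
\end{figure}

Each crossing $c$ occupies two adjacent columns, separated by a grid line $\beta_c$. They contain four markings $m_1,\dots,m_4$, numbered from the bottom. For $i\in\{1,2,3\}=\Z/3$, we say that $c$ is in \emph{position $i$} if $m_i$ and $m_4$ are in the right column and the other two markings are in the left column. Thus each function $I\colon c(D)\to\Z/3$ gives a grid diagram $\G_I$, and $I\equiv2$ gives $\G$. Markings never change rows, and we identify them across the different $\G_I$.

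The ends leading to $m_1,\dots,m_4$ occur clockwise around the box, and the overstrand joins $m_1$ to $m_3$. The Khovanov $0$-resolution joins each end of the overstrand to the next end clockwise, so it is position $3$. Therefore \emph{positions $1$ and $3$ are respectively the $0$- and $1$-resolutions for the mirror diagram $m(D)$}. The vertices of the cube are the functions $I\colon c(D)\to\{1,3\}$, and the height $|I|$ is the number of crossings in position $3$.

\subsection{The ground ring and the weighted grid complex}

View the grid as a torus. A \emph{state} $\x$ is a set of $N$ lattice points, one on each horizontal and each vertical circle. Its parity is that of the corresponding permutation. A rectangle $\phi$ from $\x$ to $\y$ has its lower left and upper right corners in $\x$ and its other two corners in $\y$, the remaining points of $\x$ and $\y$ being the same. It is \emph{empty} if its interior misses $\x$.

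Fix a sign assignment $\epsilon(\phi)=\pm1$ as in \cite[\S4.1]{MOST}; it does not involve the markings. Given a weight $\omega(z)$ in a commutative ring for each square $z$, define an odd operator on the free module generated by the states:
\[
\partial\x=\sum_{\y}\ \sum_{\phi\colon\x\to\y\text{ empty}}\epsilon(\phi)\,\omega(\phi)\,\y,\qquad \omega(\phi)=\prod_{z\subset\phi}\omega(z).
\]
A composite of two empty rectangles joining distinct states has exactly two decompositions, and they have opposite signs. The composites from $\x$ to itself are the rows, with sign $+1$, and the columns, with sign $-1$, each occurring once \cite[\S\S2.2, 4.1]{MOST}. Hence
\begin{equation}\label{curv}
\partial^2=\sum_{\text{rows}}\ \prod_{z\in\text{row}}\omega(z)-\sum_{\text{columns}}\ \prod_{z\in\text{column}}\omega(z).
\end{equation}

Take a variable $U_m$ for each of the $2N$ markings. Let $h_i$ be the sum of the two variables in row $i$, and let
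\[
R=\Z[U_m]/(h_1).
\]
When a crossing $c$ is fixed we write $U_i$ for $U_{m_i}$, and we often omit $c$ from the notation. Let $P$ be obtained from $R$ by adjoining, at each crossing, variables $a_i,b_i$ with $a_ib_i=U_i$ for $i=1,2,3$. Both $R$ and $P$ are polynomial rings over $\Z$.

Give the two possible squares of $m_i$ the weights $a_i$ (left) and $b_i$ (right). Give the square of every other marking $m$ the weight $U_m$, and all remaining squares the weight $1$. Let $(B,\partial)$ be the resulting free $P$-module with its operator. For $\{i,j,k\}=\{1,2,3\}$ put
\[
f_i=a_i-b_jb_k,\qquad g_i=a_ja_k-b_iU_4 .
\]
Then $f_ig_i=(a_1a_2a_3+b_1b_2b_3U_4)-(U_jU_k+U_iU_4)$. So \eqref{curv} gives, for every $I\colon c(D)\to\Z/3$,
\begin{equation}\label{wI}
\partial^2+\sum_c f^c_{I(c)}g^c_{I(c)}=w_I:=\sum_{\text{rows}}U_mU_{m'}-\sum_{\text{columns of }\G_I}U_mU_{m'},
\end{equation}
where $m,m'$ are the two markings in the given row or column.

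\subsection{The Clifford module}\label{cliff}

Consider the lattice with orthogonal basis $\kappa_1,\dots,\kappa_N$, $\rho_2,\dots,\rho_N$, where $\langle\kappa_j,\kappa_j\rangle=1$ and $\langle\rho_i,\rho_i\rangle=-1$. There is one basis vector for each column and one for each row except the first. Let $\Lambda$ be the sublattice of vectors whose coordinates sum to zero. For any bijection $\pi$ from rows to columns, set
\begin{equation}\label{hyp}
e_i=\kappa_{\pi(i)}-\rho_i,\qquad e_i^*=\sum_{j=2}^{i}(\rho_j-\kappa_{\pi(j-1)})\qquad(2\le i\le N).
\end{equation}
These vectors form a basis of $\Lambda$, since they span the consecutive differences of the sequence $\kappa_{\pi(1)},\rho_2,\kappa_{\pi(2)},\dots,\rho_N,\kappa_{\pi(N)}$. They satisfy $\langle e_i,e_j\rangle=\langle e_i^*,e_j^*\rangle=0$ and $\langle e_i,e_j^*\rangle=\delta_{ij}$.

The Clifford algebra of $\Lambda$ is generated over $\Z$ by the odd elements $\lambda\in\Lambda$, with $\lambda^2=\frac12\langle\lambda,\lambda\rangle\in\Z$. Thus $\lambda\mu+\mu\lambda=\langle\lambda,\mu\rangle$. It acts on the exterior algebra $S=\bigwedge[e_2,\dots,e_N]$, with $e_i$ acting by multiplication and $e_i^*$ by contraction, and this action identifies it with the matrix algebra $\End_\Z(S)$. By Morita equivalence, \emph{the module $S$ is independent of $\pi$ up to isomorphism and a shift of parity}. We fix one such module.

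Let $s_j$ be the sum of the two variables in column $j$ of $\G_I$, and define
\[
\sigma_I=\sum_{j=1}^N s_j\kappa_j-\sum_{i=2}^N h_i\rho_i .
\]
Its coordinates sum to $h_1=0$, so $\sigma_I\in R\otimes\Lambda$. Since each marking lies in one row and one column,
\begin{equation}\label{sigma}
\sigma_I^2=\tfrac12\Big(\sum_js_j^2-\sum_ih_i^2\Big)=-w_I .
\end{equation}
For each crossing $c$, let $\theta_c=\kappa_{\mathrm{right}}-\kappa_{\mathrm{left}}\in\Lambda$ be the difference of its two columns. Then $\theta_c^2=1$, and distinct $\theta_c$ anticommute.

\subsection{The vertex and edge maps}

Let $E$ be the exterior algebra on odd generators $\xi_c$, one for each crossing, and let $\xi_c^*$ denote contraction. On $B\otimes S\otimes E$ define
\[
d^I=\partial+\sigma_I+\sum_c\big(f^c_{I(c)}\xi_c^*+g^c_{I(c)}\xi_c\big).
\]
By \eqref{wI} and \eqref{sigma}, $(d^I)^2=0$. At each crossing $c$ and for $i\in\Z/3$, define the odd operator
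\[
\Psi^c_i=b_i\,\theta\xi^*\xi+b_{i-1}\,\theta\xi\xi^*+\xi^*-a_{i+1}\,\xi .
\]
It involves only $\theta_c,\xi_c,\xi_c^*$ and scalars. Consequently
\begin{equation}\label{anti}
\Psi^c_i\text{ anticommutes with }\Psi^{c'}_j\text{ and with }\xi_{c'}\text{ whenever }c'\ne c.
\end{equation}

Fix $c$ and the positions of all other crossings, and write $d^{(i)}$ for $d^I$ when $I(c)=i$. The next lemma is the main computation of the paper.

\begin{lem}\label{identities}
For each $i\in\Z/3$,
\[
d^{(i-1)}\Psi_i+\Psi_id^{(i)}=0,\qquad
\Psi_{i-1}\Psi_i+d^{(i+1)}\xi+\xi d^{(i)}=0,\qquad
\Psi_{i+1}\xi+\xi\Psi_i=1 .
\]
\end{lem}

\begin{proof}
Write elements as $x+\xi y$, where $x$ and $y$ do not involve $\xi=\xi_c$. Let $\partial_i=d^{(i)}-f_i\xi^*-g_i\xi$. In the coordinates $(x,y)$,
\[
d^{(i)}=\begin{pmatrix}\partial_i&f_i\\g_i&-\partial_i\end{pmatrix},\qquad
\Psi_i=\begin{pmatrix}b_i\theta&1\\-a_{i+1}&-b_{i-1}\theta\end{pmatrix},\qquad
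\xi=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
Every term of $\partial_i$ other than $\sigma_I$ is independent of $i$ and anticommutes with $\theta$. Let $\{i,j,k\}=\{1,2,3\}$. Passing from position $j$ to position $i$ moves $m_i$ to the right and $m_j$ to the left, and in position $i$ we have $\langle\theta,\sigma_I\rangle=U_4+U_i-U_j-U_k$. Hence
\[
\partial_i-\partial_j=(U_i-U_j)\theta,\qquad \theta\partial_i+\partial_j\theta=U_4-U_k .
\]
All these formulas are invariant under cyclic permutation of $1,2,3$, so it is enough to treat $i=1$. The matrix $d^{(3)}\Psi_1+\Psi_1d^{(1)}$ equals
\[
\begin{pmatrix}
b_1(U_4-U_2)+g_1-a_2f_3&(U_3-U_1+b_1f_1-b_3f_3)\,\theta\\[2pt]
\big(a_2(U_3-U_1)+b_1g_3-b_3g_1\big)\theta&b_3(U_4-U_2)+g_3-a_2f_1
\end{pmatrix}.
\]
Each entry vanishes on substituting the definitions of $f_i,g_i$ and using $U_i=a_ib_i$. For the second identity,
\[
\Psi_3\Psi_1=\begin{pmatrix}-f_2&0\\(U_2-U_1)\theta&-f_1\end{pmatrix},\qquad
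d^{(2)}\xi+\xi d^{(1)}=\begin{pmatrix}f_2&0\\\partial_1-\partial_2&f_1\end{pmatrix}.
\]
For the third,
\[
\Psi_2\xi+\xi\Psi_1=\begin{pmatrix}1&0\\-b_1\theta&0\end{pmatrix}+\begin{pmatrix}0&0\\b_1\theta&1\end{pmatrix}=1.\qedhere
\]
\end{proof}

\subsection{Gradings and the definition of $\widehat C(D)$}\label{gradings}

The complex for $\G_I$ will be a direct summand of $B\otimes S\otimes E$, singled out by an auxiliary grading. Let $\Gamma=\bigoplus_c\Gamma_c$, where $\Gamma_c$ is the abelian group generated by $\gamma_1,\gamma_2,\gamma_3$ with $\gamma_1+\gamma_2+\gamma_3=0$. The element $\tau_i=\gamma_1+\dots+\gamma_i$ depends only on $i$ modulo $3$. Give $a_i$ and $b_i$ the $\Gamma$-degrees $\gamma_i$ and $-\gamma_i$, and put $R$ and $S$ in degree $0$. Give a state $\x$ the $\Gamma_c$-degree $\tau_n$, where $n$ is the number of markings among $m_1,m_2,m_3$ lying below the point $\x\cap\beta_c$.

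The operator $\partial$ preserves this grading. Indeed, a rectangle with its right side on $\beta_c$ moves the point on $\beta_c$ downward, and acquires a factor $a_i$ for each $m_i$ passed. A rectangle with its left side on $\beta_c$ moves the point upward, and acquires a factor $b_i$ for each $m_i$ passed. Any other rectangle contains both or neither of the squares $a_i,b_i$.

\begin{defn}
For $I\colon c(D)\to\Z/3$, let $C(I)\subset B\otimes S\otimes E$ be the $R$-submodule spanned by the elements $x\otimes\prod_{c\in T}\xi_c$, where $T\subset c(D)$ and $x\in B\otimes S$ has $\Gamma_c$-degree $\tau_{I(c)}$ for $c\notin T$ and $\tau_{I(c)-1}$ for $c\in T$.
\end{defn}

In the matrix notation, the coordinates $(x,y)$ have $\Gamma_c$-degrees $(\tau_i,\tau_{i-1})$ when $c$ is in position $i$. Since $f_i$ and $g_i$ have degrees $\gamma_i$ and $-\gamma_i$, the differential $d^I$ preserves $C(I)$. Write $C^{(i)}$ for $C(I)$ when $I(c)=i$ and the other positions are fixed. The matrices show that
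\[
\Psi_i\colon C^{(i)}\to C^{(i-1)},\qquad \xi\colon C^{(i)}\to C^{(i+1)} .
\]

There is also a $\Q$-grading $\deg$, which will become $-\frac12\gr_\delta$. Put $S$ in degree $0$ and set
\[
\deg U_m=1,\qquad\deg a_i=\tfrac23,\qquad\deg b_i=\tfrac13,\qquad\deg\xi_c=-\tfrac13 .
\]
A set $\Y$ of squares, one in each row and column, has a Maslov function $M_\Y$ satisfying $M_\Y(\x)-M_\Y(\y)=1-2\#(\phi\cap\Y)$ for each empty rectangle $\phi\colon\x\to\y$ \cite[\S2.2]{MOST}. Orient the three diagrams $\G_I$ with $I$ constant. Their $O$'s and $X$'s give six such sets, and a square $z$ lies in exactly $3\deg\omega(z)$ of them. Let $-\deg\x$ be the average of the six Maslov functions. Then $\deg\omega(\phi)+\deg\y=\deg\x+1$. It follows that $d^I$ has degree $1$ and $\Psi_i$ has degree $\frac13$.

\begin{defn}
Let $C^-(D)=\bigoplus_IC(I)$, summed over the vertices $I\colon c(D)\to\{1,3\}$, with $\deg$ raised by $\frac23|I|$ on $C(I)$. Its differential on $C(I)$ is
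\[
d=d^I+\sum_{c\,:\,I(c)=1}\Psi^c_1,
\]
where $\Psi_1^c$ maps to the summand in which $c$ has been moved to position $3$. The \emph{reduced complex} is
\[
\widehat C(D)=C^-(D)\otimes_R\bigotimes_{j=1}^l\big(R\xrightarrow{\,U_{p_j}\,}R\big),
\]
where the new arrows are odd and raise the height by $1$.
\end{defn}

By \eqref{anti} and the first identity of Lemma \ref{identities}, $d^2=0$. Both differentials are odd and have degree $1$, and both complexes are filtered by height.

\subsection{The skein triangle}

Lemma \ref{identities} is a strict form of the triangle detection criterion of \cite[Lemma 4.2]{OS05}, so we can write down the resulting equivalence.

\begin{lem}\label{triangle}
The mapping cone of $\Psi_1\colon C^{(1)}\to C^{(3)}$ is homotopy equivalent to $C^{(2)}$ over $R$, by maps that are homogeneous for $\deg$.
\end{lem}

\begin{proof}
The cone is $C^{(1)}\oplus C^{(3)}$, with the second summand raised by $\frac23$ and with differential $d(x,y)=(d^{(1)}x,\Psi_1x+d^{(3)}y)$. Put
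\[
F(x,y)=\xi x+\Psi_3y,\qquad G(z)=(\Psi_2z,\xi z),\qquad H(x,y)=(\xi y,0).
\]
The first two identities of Lemma \ref{identities} say that $F$ and $G$ anticommute with the differentials, so they are chain maps up to the usual parity sign. Their degrees are $-\frac13$ and $\frac13$. The last two identities give $FG=1$ and
\[
GF+dH+Hd=\begin{pmatrix}\Psi_2\xi+\xi\Psi_1&\Psi_2\Psi_3+d^{(1)}\xi+\xi d^{(3)}\\0&\Psi_1\xi+\xi\Psi_3\end{pmatrix}=1.\qedhere
\]
\end{proof}

\section{Background}\label{background}

\subsection{Khovanov homology}\label{khback}

We use the Frobenius algebra $\Z[X]$ over $\Z[X^2]$; see \cite{Kh06}. To a complete resolution with $n$ circles it assigns
\[
\mathcal A_n=\Z[X_1,\dots,X_n]/(X_i^2-X_j^2),
\]
with one variable for each circle. This is a free $\Z[X_1]$-module of rank $2^{n-1}$. A point of the diagram acts by the variable of the circle through it, and the edge maps commute with these actions. A merge sends $1$ to $1$. A split sends $1$ to $X+X'$, the sum of the variables of the two new circles.

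Choosing signs on the edges so that every square anticommutes gives the complex $\CKh^-(D)$. Any two such choices give isomorphic complexes. Up to a shift, $\gr_h$ is the height. The differential and each variable lower $\gr_\delta$ by $2$.

The reduced homology $\overline{\Kh}(L)$ is the homology of $\CKh^-(D)/(X_{p_1})$. Following \cite{Do}, $\widehat{\Kh}(L)$ is the homology of
\[
\widehat{\CKh}(D)=\CKh^-(D)\otimes\mathrm{Koszul}(X_{p_1},\dots,X_{p_l}),
\]
where the Koszul arrows raise $\gr_h$ by $1$ and preserve $\gr_q$. For coefficients in $\kk$, tensor these complexes with $\kk$. Since $X_{p_1}$ acts injectively on $\CKh^-(D)\otimes\kk$, the first Koszul factor may be replaced by the quotient by $X_{p_1}$. Each further factor is a mapping cone. Thus, for a knot $K$ and for a field $\F$ respectively,
\begin{equation}\label{pointed}
\widehat{\Kh}(K;\kk)\cong\overline{\Kh}(K;\kk),\qquad \rk\widehat{\Kh}(L;\F)\le2^{l-1}\rk\overline{\Kh}(L;\F).
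\end{equation}

\subsection{Grid homology}

Let $\G$ be any oriented grid diagram of an $n$-component link. Number its $O$'s so that $O_j$ lies on the $j$th component for $j\le n$. Give $O_i$ the weight $u_i$, every $X$ on the $j$th component the weight $v_j$, and unmarked squares the weight $1$. By \eqref{curv} this defines a chain complex $\GC(\G)$ over $\Z[u_1,\dots,u_N,v_1,\dots,v_n]$.

Its differential preserves the Alexander gradings $A_1,\dots,A_n$. Here $v_j$ raises $A_j$ by $1$, and the $u_i$ on the $j$th component lower it by $1$. Up to sign and a constant, $A_j(\x)$ is the sum of the winding numbers of the $j$th component around the points of $\x$ \cite[\S2.2]{MOST}. There is also a grading $\deg$ in which all variables have degree $1$ and $\deg\omega(\phi)+\deg\y=\deg\x+1$ for each empty rectangle. It is unique up to a shift, because empty rectangles connect all the states. We will use the three quotients
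\[
\GC(\G)/(v_j-1),\qquad \GC'(\G)=\GC(\G)/(u_j+v_j),\qquad \widehat{\GC}(\G)=\GC(\G)/(u_j,v_j),
\]
where $j$ runs from $1$ to $n$. On the last of these, $-2\deg=2M-2A$ up to a shift. Its homology is denoted $\widehat{\GH}(\G)$. We quote two results.

\begin{thm}[{\cite[Theorem 1.2]{MOST}}]\label{invariance}
The Alexander multi-filtered quasi-isomorphism type of $\GC(\G)/(v_j-1)$ over $\Z[u_1,\dots,u_n]$ is an invariant of the oriented link. In particular, so are its homology and the multigraded group $\widehat{\GH}(\G)$.
\end{thm}

\begin{thm}[\cite{MOS}; over $\Z$, \cite{Sa}]\label{gridhfk}
If $\G$ represents $L$, then $\widehat{\GH}(\G)\cong\hfk(L;\Z)$ as groups graded by $M$ and $A=\sum_jA_j$.
\end{thm}

The same then holds over $\kk$, by the universal coefficient theorem. For an $n$-component link there are $2^{n-1}$ sign conventions for $\hfk$, and we use the one that corresponds to the standard grid signs \cite{Sa}. For knots there is no choice.

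If $O_i$ and $O_{i'}$ share a row and a column, respectively, with the same $X$, then differentiating \eqref{curv} with respect to the weight of that $X$ gives a homotopy between $u_i$ and $u_{i'}$. So \emph{the $u_i$ on a given component are homotopic on $\GC(\G)$}, by homotopies linear in all the variables. The following consequences are standard.

\begin{lem}\label{standard}
\textup{(a)} For any $\G$, the homology of $\GC(\G)/(v_j-1)$ is $\Z[u]$, with every $u_i$ acting as $u$.

\textup{(b)} If $\G$ represents an unlink, then $\widehat{\GH}(\G)$ lies in a single Alexander multigrading.
\end{lem}

\begin{proof}
(a) This complex does not depend on the $X$'s, so we may put each $X$ immediately to the right of the $O$ in its row, cyclically. The diagram then represents the unknot, and all the $u_i$ are homotopic. By Theorem \ref{invariance} we can compute with the $2\times2$ grid, whose complex is the cone of $u_1-u_2$ on $\Z[u_1,u_2]$.

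(b) By Theorem \ref{invariance} we may take $\G$ to consist of $n$ diagonal blocks of size $2\times2$. Each component winds around just one lattice point, so each $A_j$ takes only two consecutive values on states. The variables $u_{n+1},\dots,u_{2n}$ are null-homotopic on $\widehat{\GC}(\G)$. Setting them to zero therefore gives a complex, spanned over $\Z$ by the states, with homology $\widehat{\GH}(\G)\otimes W_1\otimes\dots\otimes W_n$. Here $W_j\cong\Z^2$ has two generators whose $A_j$-gradings differ by $1$. Hence $A_j$ is constant on $\widehat{\GH}(\G)$.
\end{proof}

\section{The homology of $C(I)$ as an $R$-module}\label{vertex}

We first show that $C(I)$ is a model for $\GC'(\G_I)$. The tool is the usual elimination of a Koszul factor from a matrix factorization; compare \cite{KR}.

\begin{lem}\label{koszul}
Let $V$ be a module with an odd endomorphism $\partial$ such that $\partial^2=-fg$, where $f,g$ are scalars and $f$ acts injectively on $V$. Then $x+\xi y\mapsto x$ is a quasi-isomorphism
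\[
(V\oplus\xi V,\ \partial+f\xi^*+g\xi)\longrightarrow(V/fV,\ \partial).
\]
\end{lem}

\begin{proof}
It is a surjective chain map, and $fx+\xi y\mapsto\xi x$ is a contraction of its kernel.
\end{proof}

\begin{lem}\label{model}
Let $I\colon c(D)\to\Z/3$. Choose any orientation of $\G_I$, and any markings $O_1,\dots,O_n$, one on each component, with $O_1$ in row $1$. There is an $R$-linear quasi-isomorphism
\[
C(I)\longrightarrow\GC'(\G_I)
\]
preserving $\deg$ up to a shift, where $U_m$ acts on the target by the weight of $m$.
\end{lem}

\begin{proof}
\emph{Step 1: removing $E$.} Each $f^c_{I(c)}$ eliminates its own variable $a^c_{I(c)}$, so these elements form a regular sequence in $P$. Applying Lemma \ref{koszul} at each crossing, we may replace $C(I)$ by the part of $(B/(f^c_{I(c)})_c)\otimes S$ in $\Gamma$-degree $\sum_c\tau^c_{I(c)}$, with differential $\partial+\sigma_I$.

At a crossing in position $i$, put $j=i+1$ and $k=i+2$, and specialize
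\[
a_i,\,b_j,\,b_k\mapsto1,\qquad b_i\mapsto U_i,\qquad a_j\mapsto U_j,\qquad a_k\mapsto U_k .
\]
This kills $f_i$. It carries $(B,\partial)$ to the free $R$-module $(B_I,\partial)$ in which each marking $m$ of $\G_I$ has weight $U_m$ and all other squares have weight $1$.

We claim that specialization is bijective in our $\Gamma$-degree. This can be checked one state and one crossing at a time. Modulo $f_i$, the local variables generate the polynomial ring $\Z[a_j,a_k,b_i,b_j,b_k]$. A state has $\Gamma_c$-degree $\tau_i$, $\tau_j$ or $\tau_k$, so its coefficient must have degree $0$, $-\gamma_j$ or $-\gamma_j-\gamma_k$. Write this degree as $-\mu\gamma_j-\nu\gamma_k$ with $\mu,\nu\in\{0,1\}$. The monomials of this degree are exactly
\[
a_j^{\,p}\,a_k^{\,q}\,b_i^{\,t}\,b_j^{\,p+t+\mu}\,b_k^{\,q+t+\nu}\qquad(p,q,t\ge0).
\]
They map bijectively to the monomials $U_j^pU_k^qU_i^t$, which proves the claim. We have obtained a quasi-isomorphism from $C(I)$ to $(B_I\otimes S,\partial+\sigma_I)$.

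\emph{Step 2: removing $S$.} For $i>n$, let $\pi$ send the row of $O_i$ to the column of $O_i$. For $j\le n$, let it send the row of $O_j$ to the column of $O_{j+1}$, with this index read modulo $n$. In the basis \eqref{hyp} for this $\pi$,
\[
\sigma_I=\sum_{i=2}^N(y_ie_i^*+y_i'e_i),\qquad y_i=\langle\sigma_I,e_i\rangle=s_{\pi(i)}-h_i,
\]
for some linear forms $y_i'$. The relations $y_2=\dots=y_N=0$ also imply $s_{\pi(1)}=h_1$, because $\sum s_j=\sum h_i$.

For $i>n$, the relation from the row of $O_i$ equates the variables of the two $X$'s adjacent to $O_i$. Together these relations say that all $X$'s on the $j$th component have the same variable $v_j$. Writing $u_i$ for the variable of $O_i$, the remaining relations say that the sums $u_j+v_j$ for $j\le n$ are all equal. Their common value is $u_1+v_1=h_1=0$. Thus
\[
R/(y_2,\dots,y_N)=\Z[u_1,\dots,u_N],\qquad B_I/(y_2,\dots,y_N)=\GC'(\G_I).
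\]
The linear forms in $R$ make up a lattice of rank $2N-1$, and its quotient by $y_2,\dots,y_N$ is free of rank $N$. So the $y_i$ are part of a basis, and they form a regular sequence. Now apply Lemma \ref{koszul} with $\xi=e_i$ and $f=y_i$, for $i=2,\dots,N$.

Both steps induce on their targets a grading in which the variables and the rectangle terms of $\partial$ have degree $1$. This is $\deg$, up to a shift.
\end{proof}

\begin{thm}\label{unlink}
Suppose that $\G_I$ represents an $n$-component unlink, with any orientation. Then $H_*(C(I))\cong\mathcal A_n$, where a marking $m$ on the $j$th component acts by $U_m=X_j$ if it is an $O$ and by $U_m=-X_j$ if it is an $X$. The generator $1$ can be taken homogeneous for both $\deg$ and parity.
\end{thm}

\begin{proof}
Let $Q=\Z[u_1,\dots,u_n,v_1,\dots,v_n]$. As a $Q$-module, $\GC(\G_I)=Q\otimes\widehat{\GC}(\G_I)$. Its differential is that of $\widehat{\GC}(\G_I)$ plus a term $\eta$ with coefficients in the ideal $(u_j,v_j)$. By Lemma \ref{standard}(b), $\widehat{\GC}(\G_I)=V\oplus V'$, where $V$ lies in one Alexander multigrading and $V'$ is acyclic. As an acyclic complex of free abelian groups, $V'$ has a homogeneous contraction $h$, which we extend by zero on $V$.

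The map $h\eta$ preserves $\deg$ and raises the polynomial degree in $Q$. Since $\deg$ is bounded below on $\widehat{\GC}(\G_I)$, this map is locally nilpotent. The homological perturbation lemma \cite{Gu} therefore cancels $V'$: the complex $\GC(\G_I)$ is homotopy equivalent over $Q$ to $Q\otimes V$, with a differential that still preserves the Alexander multigrading.

The entries of this differential have multigrading zero, so they lie in $Q_0=\Z[t_1,\dots,t_n]$, where $t_j=u_jv_j$. In other words,
\[
\GC(\G_I)\simeq Q\otimes_{Q_0}C_0
\]
for a complex $C_0$ of free $Q_0$-modules. Setting $v_j=1$ and using Lemma \ref{standard}(a) gives $H_*(C_0)\cong Q_0/(t_i-t_j)$. Setting $v_j=-u_j$ instead is the base change $Q_0\to\Z[u_1,\dots,u_n]$, $t_j\mapsto-u_j^2$, which is flat. Hence
\[
H_*(\GC'(\G_I))\cong\Z[u_1,\dots,u_n]/(u_i^2-u_j^2).
\]
Each $X$ on the $j$th component acts as $-u_j$ by definition, and each $O$ on it acts as $u_j$ by the homotopies above. Lemma \ref{model} now gives the isomorphism. Finally, this graded module is bounded below, and its quotient by all the $U_m$ is $\Z$. So it has a homogeneous generator by the graded Nakayama lemma, and we take that generator to be $1$.
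\end{proof}

\section{Relationship with Khovanov homology}\label{khovanov}

Color the regions of $D$ as a checkerboard, and orient each edge as part of the boundary of the adjacent black region. This orients all the complete resolutions at once. The direction of each horizontal segment, and hence the type $O$ or $X$ of each marking, is the same at every vertex of the cube. Let $U_m$ act on $\CKh^-(m(D))$ as the variable of the circle through $m$, with sign $+$ for an $O$ and $-$ for an $X$. The Khovanov edge maps are then $R$-linear.

For each vertex $I$, Theorem \ref{unlink} identifies $H_I=H_*(C(I))$ with the summand of $\CKh^-(m(D))$ at $I$. This is a cyclic $R$-module.

\begin{lem}\label{edges}
For each edge $I\to J$ of the cube, the map $\psi\colon H_I\to H_J$ induced by $\Psi_1^c$ is the Khovanov edge map, up to sign.
\end{lem}

\begin{proof}
The two resolutions have $n$ and $n+1$ circles, in some order. Putting $c$ in position $2$ instead gives a diagram with one crossing, which represents the $n$-component unlink. By Lemma \ref{triangle} and Theorem \ref{unlink}, there is an exact sequence of $\Z[U_{p_1}]$-modules
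\[
0\to\coker\psi\to\mathcal A_n\to\ker\psi\to0 .
\]
So $\coker\psi$ is torsion-free, as is $\ker\psi\subset H_I$, and their ranks add up to $2^{n-1}$. The ranks of $H_I$ and $H_J$ differ by $2^{n-1}$. It follows that $\coker\psi=0$ for a merge and $\ker\psi=0$ for a split.

For a merge, $\psi(1)$ is a homogeneous generator of $H_J$, so $\psi(1)=\pm1$.

For a split, let $X,X'$ be the variables of the two new circles. Choosing a marking on each gives an element of $R$ that acts as $0$ on $H_I$ and as $X-X'$ on $H_J$. Hence the image of $\psi$ lies in the annihilator of $X-X'$ in $H_J=\mathcal A_n[X']/(X'^2-X^2)$. This annihilator is $(X+X')H_J$, which has rank $2^{n-1}$. The image has the same rank and $\coker\psi$ is torsion-free, so the image equals $(X+X')H_J$. By homogeneity, $\psi(1)=\pm(X+X')$.

In both cases $\psi$ is determined by $\psi(1)$, since $H_I$ is cyclic.
\end{proof}

\begin{thm}\label{Eone}
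For the height filtration, the complex $(E_1,d_1)$ of $C^-(D)$ is isomorphic to $\CKh^-(m(D))$ over $R$, and that of $\widehat C(D)$ is isomorphic to $\widehat{\CKh}(m(D))$. Up to shifts, the height is $\gr_h$, the grading $-2\deg$ is $\gr_\delta$, and the parity is $\gr_h$ modulo $2$.
\end{thm}

\begin{proof}
By Lemma \ref{edges}, $d_1$ consists of the Khovanov edge maps with some signs. The unsigned maps commute around each square. Their composite is not zero, since setting every circle variable equal to $1$ sends the image of $1$ to $1$, $2$ or $4$. As the modules are torsion-free, $d_1^2=0$ forces the four signs around each square to have product $-1$. Thus $(E_1,d_1)\cong\CKh^-(m(D))$.

The additional arrows of $\widehat C(D)$ raise the height by $1$, so they contribute the maps $U_{p_j}=\pm X_{p_j}$ to $d_1$. The signs do not affect the isomorphism type of a Koszul complex, and we obtain $\widehat{\CKh}(m(D))$.

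Every vertex module is cyclic and every edge map is non-zero. Hence a grading on $E_1$ is determined, up to a shift, by the degrees of the variables and of $d_1$. Both degrees are $-2$ for $-2\deg$ and for $\gr_\delta$. For the parity and for $\gr_h$ modulo $2$, they are $0$ and $1$.
\end{proof}

\section{Relationship with $\hfk(L)$}\label{floer}

\begin{thm}\label{total}
There are quasi-isomorphisms $C^-(D)\to\GC'(\G)$ and $\widehat C(D)\to\widehat{\GC}(\G)$ that preserve $\deg$ up to a shift.
\end{thm}

\begin{proof}
For $Z\subset c(D)$, let $C_Z$ be the cube complex defined like $C^-(D)$, but with the crossings in $Z$ held in position $2$. Thus $C_\emptyset=C^-(D)$, and $C_{c(D)}=C(I)$ for $I\equiv2$.

Let $c\notin Z$, and let $\mathbf C^{(i)}$ be the cube in which, in addition, $c$ is held in position $i$. Then $C_Z$ is the cone of $\Psi_1^c\colon\mathbf C^{(1)}\to\mathbf C^{(3)}$, and $C_{Z\cup\{c\}}=\mathbf C^{(2)}$. The differential of $\mathbf C^{(i)}$ is the sum of the vertex differentials $d^{(i)}$ and of edge maps at other crossings. These edge maps are given by the same formulas for every $i$, and by \eqref{anti} they anticommute with $\xi_c$ and all the $\Psi^c_j$. So the three identities of Lemma \ref{identities} hold for the complexes $\mathbf C^{(i)}$. The proof of Lemma \ref{triangle} used nothing else, and it gives $C_Z\simeq C_{Z\cup\{c\}}$.

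By induction, $C^-(D)\simeq C_{c(D)}$ over $R$. Lemma \ref{model}, applied with the orientation of $L$ and with $O_j=p_j$, gives an $R$-linear quasi-isomorphism from this complex to $\GC'(\G)$. Taking successive cones of $U_{p_1},\dots,U_{p_l}$ preserves quasi-isomorphisms. On $\GC'(\G)$ these elements act as the regular sequence $u_1,\dots,u_l$, so the iterated cone maps quasi-isomorphically onto $\GC'(\G)/(u_1,\dots,u_l)=\widehat{\GC}(\G)$.
\end{proof}

\section{Constructing the spectral sequence}\label{final}

\begin{proof}[Proof of Theorems \ref{main}, \ref{degrees} and \ref{links}]
Let $D$ be a diagram of $m(L)$, and filter $\widehat C(D)\otimes\kk$ by height. The filtration is finite, so its spectral sequence converges.

Over $\Z$, the vertex complexes and their homologies are free abelian groups. Hence forming $(E_1,d_1)$ commutes with tensoring with $\kk$, and Theorem \ref{Eone} gives $E_2\cong\widehat{\Kh}(L;\kk)$. A quasi-isomorphism between complexes of free abelian groups remains one after tensoring with $\kk$. So by Theorems \ref{total} and \ref{gridhfk}, the total homology is $\hfk(m(L);\kk)$. The grading $-2\deg$ is defined on the whole spectral sequence, and up to shifts it is $\gr_\delta$ at both ends.

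The differential $d_r$ raises $\gr_h$ by $r$ and lowers $\gr_\delta$ by $2$, so it raises $\gr_q$ by $2r-2$. It also reverses parity, which agrees with $\gr_h$ modulo $2$ up to a shift. Hence $d_r=0$ for even $r\ge2$. This proves Theorem \ref{links}. For a knot, \eqref{pointed} identifies $E_2$ with $\overline{\Kh}(K;\kk)$, which gives Theorems \ref{main} and \ref{degrees}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{rank} and \ref{linkrank}]
Theorem \ref{links} for $m(L)$, together with \eqref{pointed}, gives
\[
\rk\hfk(L;\F)\le\rk\widehat{\Kh}(m(L);\F)\le2^{l-1}\rk\overline{\Kh}(m(L);\F).
\]
Mirroring dualizes the reduced Khovanov complex, so it does not change the last rank.
\end{proof}

\begin{rem}
Filtering $C^-(D)$ instead gives a spectral sequence over $\Z$ from the homology of $\CKh^-(m(D))$ to the homology of $\GC'(\G)$. The latter is a signed grid analogue of the unoriented link Floer homology of \cite{OSS,Na1}. Over $\Z/2$, a spectral sequence of this kind was constructed in \cite{Na2}. We do not know whether our differentials agree with those of \cite{Do} or \cite{Na2}.
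\end{rem}

\begin{thebibliography}{MOST07}

\bibitem[BL12]{BL} J. A. Baldwin and A. S. Levine, \emph{A combinatorial spanning tree model for knot Floer homology}, Adv. Math. \textbf{231} (2012).

\bibitem[BLS17]{BLS} J. A. Baldwin, A. S. Levine and S. Sarkar, \emph{Khovanov homology and knot Floer homology for pointed links}, J. Knot Theory Ramifications \textbf{26} (2017).

\bibitem[Dow24]{Do} N. Dowlin, \emph{A spectral sequence from Khovanov homology to knot Floer homology}, J. Amer. Math. Soc. \textbf{37} (2024); arXiv:1811.07848.

\bibitem[Gug72]{Gu} V. K. A. M. Gugenheim, \emph{On the chain-complex of a fibration}, Illinois J. Math. \textbf{16} (1972).

\bibitem[Kho00]{Kh00} M. Khovanov, \emph{A categorification of the Jones polynomial}, Duke Math. J. \textbf{101} (2000).

\bibitem[Kho06]{Kh06} M. Khovanov, \emph{Link homology and Frobenius extensions}, Fund. Math. \textbf{190} (2006).

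\bibitem[KR08]{KR} M. Khovanov and L. Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. \textbf{199} (2008).

\bibitem[KM11]{KM} P. B. Kronheimer and T. S. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{113} (2011).

\bibitem[Man07]{Ma} C. Manolescu, \emph{An unoriented skein exact triangle for knot Floer homology}, Math. Res. Lett. \textbf{14} (2007).

\bibitem[MOS09]{MOS} C. Manolescu, P. Ozsv\'ath and S. Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. \textbf{169} (2009).

\bibitem[MOST07]{MOST} C. Manolescu, P. Ozsv\'ath, Z. Szab\'o and D. Thurston, \emph{On combinatorial link Floer homology}, Geom. Topol. \textbf{11} (2007).

\bibitem[Nah25a]{Na1} G. Nahm, \emph{An unoriented skein exact triangle in unoriented link Floer homology}, arXiv:2501.01047.

\bibitem[Nah25b]{Na2} G. Nahm, \emph{Spectral sequences in unoriented link Floer homology}, arXiv:2505.01914.

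\bibitem[OSS17]{OSS} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{Unoriented knot Floer homology and the unoriented four-ball genus}, Int. Math. Res. Not. (2017).

\bibitem[OS04]{OS04} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. \textbf{186} (2004).

\bibitem[OS05]{OS05} P. Ozsv\'ath and Z. Szab\'o, \emph{On the Heegaard Floer homology of branched double-covers}, Adv. Math. \textbf{194} (2005).

\bibitem[OS18]{OS18} P. Ozsv\'ath and Z. Szab\'o, \emph{Kauffman states, bordered algebras, and a bigraded knot invariant}, Adv. Math. \textbf{328} (2018).

\bibitem[Ras03]{Ra03} J. Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University, 2003.

\bibitem[Ras05]{Ra05} J. Rasmussen, \emph{Knot polynomials and knot homologies}, in Geometry and topology of manifolds, Fields Inst. Commun. \textbf{47} (2005).

\bibitem[Sar11]{Sa} S. Sarkar, \emph{A note on sign conventions in link Floer homology}, Quantum Topol. \textbf{2} (2011).

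\bibitem[Sut26]{SHI} \emph{Sutured instanton homology is isomorphic to sutured Heegaard Floer homology}, preprint, arXiv:2612.38353.

\bibitem[Won17]{Wo} C.-M. M. Wong, \emph{Grid diagrams and Manolescu's unoriented skein exact triangle for knot Floer homology}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem[Zib20]{Zi} C. Zibrowius, \emph{Peculiar modules for 4-ended tangles}, J. Topol. \textbf{13} (2020).

\end{thebibliography}

\end{document}
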